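\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{teoalpha}{Theorem}
\renewcommand{\theteoalpha}{\Alph{teoalpha}}
\newtheorem{coralpha}[teoalpha]{Corollary}
\newtheorem*{conalpha*}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}

\def\cx{{\mathbb C}}
\def\rat{{\mathbb Q}}
\def\h{{\mathfrak h}}
\def\one{{\mathbf 1}}
\def\cE{{\mathcal E}}
\def\cO{{\mathcal O}}
\def\cC{{\mathcal C}}
\def\Icur{I_{\rm cur}}
\def\Iab{I_{\rm ab}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\gal}{Gal}
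\DeclareMathOperator{\Ab}{Ab}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\title{Derived equivalent fourfolds, zero-cycles, and Chow motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Orlov has conjectured that the derived category of a smooth projective variety determines its rational Chow motive. We prove the conjecture for rationally connected fourfolds in characteristic zero. We also prove it for every fourfold whose canonical class is not numerically trivial and which is not fibered over a curve in Calabi--Yau threefolds. The motives of the fourfolds are not assumed to be finite-dimensional.
\end{abstract}

\maketitle

\section*{Introduction}

Smooth projective varieties $X$ and $Y$ over a field $K$ are \emph{derived equivalent} if their bounded derived categories of coherent sheaves are equivalent as $K$-linear triangulated categories. Such an equivalence identifies the total Chow groups and the total cohomology of $X$ and $Y$, but it mixes the degrees. One expects that the degrees can always be recovered.

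\begin{conalpha*}[Orlov \cite{orlovmotives}]
Derived equivalent smooth projective varieties have isomorphic Chow motives with rational coefficients.
\end{conalpha*}

Orlov proved this when the support of the Fourier--Mukai kernel has dimension $\dim X$. Huybrechts \cite{huybrechts17} proved it for surfaces; see also \cite{fuvial}. In higher dimension, the general results in the literature concern consequences of the conjecture. Popa and Schnell \cite{popaschnell} showed that the Picard varieties of $X$ and $Y$ are isogenous. For threefolds, Achter, Casalaina-Martin and Vial \cite{ACMV} showed that the Galois representations, the coniveau filtrations and the isogeny classes of the algebraic representatives agree. For fourfolds, the equality of the Hodge numbers was completed only recently, by Antieau \cite{antieau}, following Abuaf \cite{abuafunits}; see also \cite{abuafsig}. Isomorphisms of homological motives are known for holomorphic symplectic varieties \cite{MSY,abuafforms}.

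In this paper we prove the conjecture itself for large classes of fourfolds. Our main result is\,:

\begin{teoalpha}\label{T:A}
Let $X$ and $Y$ be derived equivalent smooth projective fourfolds over a field $K\subseteq\cx$. Assume that $X$ is rationally connected or, more generally, that $X$ is uniruled and $\CH_0(X_\cx)$ is supported on a curve. Then the Chow motives of $X$ and $Y$ are isomorphic over $K$.
\end{teoalpha}

No assumption is made on $Y$. By a \emph{Calabi--Yau threefold} we mean a smooth projective threefold $F$ with trivial canonical bundle and $H^1(F,\cO_F)=0$. Our second result makes no assumption on zero-cycles\,:

\begin{teoalpha}\label{T:B}
Let $X$ and $Y$ be derived equivalent smooth projective fourfolds over a field $K\subseteq\cx$. Assume that $K_X$ is not numerically trivial, and that $X_\cx$ has no morphism to a curve whose general fiber is a Calabi--Yau threefold. Then the Chow motives of $X$ and $Y$ are isomorphic over $K$.
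\end{teoalpha}

Together, the two theorems leave only one kind of uniruled fourfold\,:

\begin{coralpha}\label{C:C}
Orlov's conjecture holds for every uniruled fourfold $X$ over $K\subseteq\cx$, except possibly when the maximal rationally connected quotient of $X_\cx$ is a threefold dominated by a Calabi--Yau threefold.
\end{coralpha}

In all these cases the main theorem of \cite{ACMV} extends to dimension four, by the functoriality properties used there. Thus the Galois representations and Hodge structures of $X$ and $Y$ are isomorphic in each degree, compatibly with the coniveau filtration, and the algebraic intermediate Jacobians and the algebraic representatives $\Ab^2$ are isogenous over $K$. Moreover, $\CH^i(X_L)\simeq\CH^i(Y_L)$ for every $i$ and every extension $L/K$. We do not settle the conjecture for all fourfolds; Remark \ref{R:open} describes what remains.

The Mukai vector of the kernel is an invertible correspondence, and the difficulty lies in its components of dimension greater than $\dim X$. Orlov suggested twisting the kernel by line bundles and keeping the middle component, but Ma, Tu and Yang \cite{MTY} have shown that this can fail in every dimension $\geq3$. We allow arbitrary unipotent corrections instead. In \S\S\ref{S:ungraded}--\ref{S:abelian} we show that such corrections suffice once the large components factor through motives of curves. Unipotent correspondences can be spread out from the generic fiber of a fibration without losing their invertibility, and this gives Theorem \ref{T:B} (\S\S\ref{S:fib}--\ref{S:threefolds}). To treat rationally connected pencils of Calabi--Yau threefolds, we use multiplication by the canonical class to carry a decomposition of the diagonal from $X$ to $Y$ (\S\ref{S:uniruled}).

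The argument builds on several earlier ideas. The triangularity argument for the Mukai vector is that of \cite{orlovmotives,huybrechts17}. The use of the signature in dimension four is due to Antieau \cite{antieau}. The study of the canonical class on the support of the kernel goes back to Kawamata \cite{kawamata}, and the restriction of equivalences to the fibers of a fibration to Toda \cite{toda}.

\subsection*{Notation}
Varieties are geometrically connected unless otherwise stated. Chow groups and motives have rational coefficients. We write $\h(V)$ for the Chow motive of $V$, so that
\[\Hom(\h(V),\h(W)(i))=\CH_{\dim W-i}(V\times W),\]
and $\overline M$ for the numerical motive attached to a Chow motive $M$. All our data are defined over a finitely generated field, so in the proofs we assume that $K\subseteq\cx$ is finitely generated. Function fields over $K$ then also embed in $\cx$, and our results apply to them.

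\section{Ungraded isomorphisms of motives}\label{S:ungraded}

For motives $M$ and $N$, put $\Hom^*(M,N)=\bigoplus_i\Hom(M,N(i))$. Only finitely many summands are nonzero. We write $f_i$ for the component of $f$ of degree $i$, and we call an invertible $f$ an \emph{ungraded isomorphism}.

A homogeneous element $x\in\End^*(M)$ of nonzero degree is nilpotent. Let $U(M)$ be the group generated by the elements $1+x$ for such $x$. We call $f\in\Hom^*(M,N)$ \emph{elementary} if $f=u\circ a$, where $u\in U(N)$ and $a:M\to N$ is an isomorphism of degree $0$. In particular, $M\simeq N$ if an elementary $f$ exists. Since $aU(M)a^{-1}=U(N)$, composites, inverses and direct sums of elementary maps are elementary.

\begin{lem}\label{L:nil}
If the homogeneous components of $x\in\End^*(M)$ generate a nilpotent non-unital ring $\mathfrak n$, then $1+x$ is elementary.
\end{lem}

\begin{proof}
The powers $\mathfrak n^r$ are graded. If $y\in\mathfrak n^r$, then each $1+y_i$ is elementary, and $(1+y)\prod_i(1+y_i)^{-1}$ lies in $1+\mathfrak n^{r+1}$. We conclude by descending induction on $r$.
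\end{proof}

A motive is \emph{of curve type} (resp.\ \emph{of abelian type}) if it is a summand of a finite sum of Tate twists of motives of curves (resp.\ of products of curves). Here the curves need not be geometrically connected. Let $\cC$ be one of these two categories. The homogeneous morphisms that factor through an object of $\cC$ span a graded ideal $I$, denoted $\Icur$ or $\Iab$. Membership in $I$ can be checked after any extension of $K$. Indeed, a factorization over an extension spreads out and specializes to one over a finite extension, and one then takes the trace.

We use two standard facts. Numerical motives form a semisimple abelian category \cite{jannsen}. For $P\in\cC$, the numerically trivial endomorphisms of $P$ form a nilpotent ideal \cite{kimura,andrekahn}. The same is then true in $\End^*(P)$: if this ring vanishes outside the degrees $[-m,m]$, then a nonzero product of homogeneous elements can be read as a product of endomorphisms of $\bigoplus_{|i|\le m}P(i)$.

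It follows that an object of $\cC$ is determined by its numerical motive, and is a finite sum of indecomposable objects. If $P\in\cC$ is indecomposable, then $\overline P$ is simple. It is not isomorphic to $\overline P(i)$ for $i\neq0$, because endomorphisms of nonzero degree are nilpotent. Hence $\End(P)$ and $\End^*(P)$ are local rings with residue division ring $\End(\overline P)$. For any motive $M$, let $m_P(M)$ be the multiplicity of $\overline P$ in $\overline M$.

Since $\overline M$ has finite length, we can write
\begin{equation}\label{E:split}
M=M_1\oplus M_2,
\end{equation}
where $M_1\in\cC$ and $M_2$ has no nonzero summand in $\cC$. Then $m_P(M_2)=0$ for every indecomposable $P\in\cC$. Otherwise some composite $P\to M_2\to P$ would be numerically the identity, hence an automorphism. Thus every morphism between $M_2$ and an object of $\cC$ is numerically trivial, and $M_1\simeq\bigoplus_PP^{\oplus m_P(M)}$.

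\begin{pro}\label{P:criterion}
Let $f\in\Hom^*(M,N)$ be an ungraded isomorphism. Assume that the components of negative degree of $f$ and $f^{-1}$ lie in $I$, and that $m_P(M)=m_P(N)$ for every indecomposable $P\in\cC$. Then $f$ is elementary.
\end{pro}

\begin{proof}
Decompose $M$ and $N$ as in \eqref{E:split}, and write $f=(f_{ij})$ and $f^{-1}=(g_{ij})$ in blocks. The off-diagonal blocks are numerically trivial. Hence $g_{11}f_{11}$ and $f_{11}g_{11}$ are unipotent, and $f_{11}$ is invertible. With $s=f_{22}-f_{21}f_{11}^{-1}f_{12}$, we have
\[
f=\begin{pmatrix}1&0\\ f_{21}f_{11}^{-1}&1\end{pmatrix}
\begin{pmatrix}f_{11}&0\\0&s\end{pmatrix}
\begin{pmatrix}1&f_{11}^{-1}f_{12}\\0&1\end{pmatrix},
\qquad s^{-1}=g_{22}.
\]
The outer factors are elementary by Lemma \ref{L:nil}. It remains to treat $f_{11}$ and $s$.

By the assumption on multiplicities, we may identify $M_1$ and $N_1$ with the same sum $\bigoplus P_j$ of indecomposable objects. Then $f_{11}$ is an invertible matrix $(x_{jk})$. As the rings $\End^*(P_j)$ are local, some entry $x_{j1}$ of the first column is invertible. If $x_{11}$ is not, we add $x_{j1}^{-1}$ times the $j$-th row to the first, which replaces $x_{11}$ by the unit $1+x_{11}$. We then clear the first row and column, and continue. These row and column operations are elementary by Lemma \ref{L:nil}, and they lead to a diagonal matrix. Each diagonal entry has the form $a(1+x)$, with $a$ an automorphism of degree $0$ and $x$ numerically trivial. By Lemma \ref{L:nil} again, $f_{11}$ is elementary.

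Now let $J=I\cap\End^*(M_2)$. Any finite set of homogeneous elements of $J$ generates a nilpotent ring. Indeed, these elements are composites $\beta_j\alpha_j$ through objects $Q_j\in\cC$, and the $\alpha_j\beta_k$ are numerically trivial elements of $\End^*(\bigoplus Q_j)$. The same holds for $N_2$. The negative components of $s$ and of $t=s^{-1}$ lie in $I$. Taking the part of degree $0$ in $ts=1$ and $st=1$, we get $t_0s_0\equiv1$ and $s_0t_0\equiv1$ modulo $I$. Hence $s_0$ is an isomorphism. Finally,
\[s_0^{-1}s=(1+p)(1+y),\]
where $p$ has only components of positive degree and $y\in J$. Both factors are elementary by Lemma \ref{L:nil}.
\end{proof}

The next lemma is our source of factorizations.

\begin{lem}\label{L:support}
Let $V$ and $W$ be smooth projective, not necessarily connected, and let $\gamma$ be a cycle of dimension $r$ on $V\times W$. Then $\gamma\in\Icur$ in each of the following cases\,:
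\begin{enumerate}
\item $r\le1$;
\item $\gamma$ is supported on a product $D\times D'$ of closed subsets with $\dim D+\dim D'\le r+1$.
\end{enumerate}
\end{lem}

\begin{proof}
We may work over $\cx$. In case (a), $\gamma$ is a combination of correspondences $b_*a^*$, where $(a,b):C\to V\times W$ and $C$ is smooth of dimension $\le1$.

In case (b), lift $\gamma$ to products of resolutions of the components of $D$ and $D'$. This reduces us to a class of codimension $\le1$ on $V\times W$, with $V$ and $W$ connected. External products factor through Tate motives. Modulo external products, a divisor class is a rational multiple of the pull-back of the Poincar\'e class of $A\times\widehat A$ under morphisms $V\to A$ and $W\to\widehat A$, where $A=\pic^0(W)$. The Poincar\'e class factors through a twist of $\h^1(\widehat A)$, which is a summand of the motive of a curve \cite{scholl}.
\end{proof}

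\section{Derived equivalence and motives of abelian type}\label{S:abelian}

From now on, $X$ and $Y$ are derived equivalent smooth projective varieties over $K$. We recall some facts from \cite{orlov} and \cite[Ch.~5 and 6]{huybrechtsFM}. The two varieties have the same dimension $n$ and the same Kodaira dimension. The equivalence has a kernel $\cE\in D^b(X\times Y)$, which satisfies $\cE\otimes\omega_X\simeq\cE\otimes\omega_Y$, and its inverse has kernel $\cE^\vee\otimes\omega_X[n]$. The Mukai vector
\[f=v(\cE)=\ch(\cE)\sqrt{\td_{X\times Y}}\in\Hom^*(\h(X),\h(Y))\]
is an ungraded isomorphism, whose inverse is the Mukai vector of the inverse kernel.

From $e^{K_X}v(\cE)=e^{K_Y}v(\cE)$ we get $(K_X-K_Y)v(\cE)=0$. Viewing a divisor class as a multiplication operator, this reads
\begin{equation}\label{E:K}
f\circ K_X=K_Y\circ f.
\end{equation}
Let $z\mapsto z^\vee$ act by $(-1)^i$ in codimension $i$. Since $\td_X^\vee=e^{K_X}\td_X$, and likewise for $Y$, we also get
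\begin{equation}\label{E:inverse}
f^{-1}=(-1)^n\;{}^t(f^\vee).
\end{equation}
Finally, by the theorem of Popa--Schnell, which holds over any field \cite[Thm.~A]{ACMV}, the abelian varieties $\pic^0(X)$ and $\pic^0(Y)$ are isogenous over $K$.

\begin{pro}\label{P:mult}
Let $V$ and $W$ be smooth projective varieties of dimension $n$, and let $P$ be an indecomposable motive of abelian type. Then $m_P(\h(V))=m_P(\h(W))$ in each of the following cases\,:
\begin{enumerate}
\item $n\le2$, and there is an ungraded isomorphism between $\h(V)$ and $\h(W)$;
\item $n=3$, and $V$ and $W$ are derived equivalent;
\item $n=4$, $V$ and $W$ are derived equivalent, and $P$ is of curve type.
\end{enumerate}
\end{pro}

\begin{proof}
The K\"unneth projectors of a product of curves are algebraic, and $\End(P)$ is local. Hence the cohomology of $P$ is pure of some weight $w$. The cohomology of a product of curves also carries polarizations given by algebraic cycles, and these are nondegenerate on Hodge substructures. We thus get morphisms $P\to P^\vee(-w)\to P$ that are bijective on cohomology. Their composite is not nilpotent, so it is an automorphism, and $P^\vee\simeq P(w)$.

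Write $m_j(V)$ for the multiplicity in $\h(V)$ of the twist of $P$ of weight $j$, where $j\equiv w\bmod2$. It vanishes unless $0\le j\le2n$, and Poincar\'e duality gives $m_j=m_{2n-j}$. An ungraded isomorphism preserves $\Hom^*(\overline P,-)$, so $\sum_jm_j(V)=\sum_jm_j(W)$.

For $j=0,1$ there is a summand $\h^j(V)$ of $\h(V)$ with cohomology $H^j(V)$, and $m_j(V)$ depends only on this summand. We have $\h^0(V)=\one$, and $\h^1(V)$ depends only on the isogeny class of $\pic^0(V)$ \cite[\S4]{scholl}. So $m_0(V)=m_0(W)$ in all cases, and $m_1(V)=m_1(W)$ in cases (b) and (c). These relations determine all the $m_j$, except when $n=4$ and $w$ is even.

In that last case $P$ is a twist of an Artin motive. We must show that the groups $N^i$ of codimension-$i$ cycles over $\bar K$ modulo numerical equivalence are the same $\gal(\bar K/K)$-modules for $V$ and $W$. By \eqref{E:inverse}, the Mukai vector gives a Galois-equivariant isometry of $N^*=\bigoplus N^i$ for the symmetric form $\deg(a^\vee\cdot b)$. It therefore preserves the equivariant signature of this form, which is a virtual real representation.

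The summands $N^0\oplus N^4$ and $N^1\oplus N^3$ contribute nothing to the signature. Let $H$ be an ample class defined over $K$. On $H\cdot N^1\subseteq N^2$, the form is positive on $H^2$ and negative definite on its orthogonal complement, by the Hodge index theorem. If $z\in N^2$ is orthogonal to $H\cdot N^1$, then the $1$-cycle $H\cdot z$ is numerically trivial, hence homologically trivial. So $z$ is primitive, and $z^2>0$ for $z\neq0$ by the Hodge--Riemann relations. The signature is therefore
\[[N^2]-2[N^1]+2,\qquad\text{whereas}\qquad[N^*]=[N^2]+2[N^1]+2.\]
These two classes determine $[N^1]=[N^3]$ and $[N^2]$.
\end{proof}

\begin{cor}\label{C:criterion}\
\begin{enumerate}
\item Every ungraded isomorphism between the motives of two smooth projective varieties of the same dimension $\le2$ is elementary.
\item Suppose $n\le4$, and let $f':\h(X)\to\h(Y)$ be any ungraded isomorphism. If the negative components of $f'$ and its inverse lie in $\Icur$, then $f'$ is elementary. If $n=3$, it suffices that they lie in $\Iab$.
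\end{enumerate}
\end{cor}

\begin{proof}
Combine Propositions \ref{P:criterion} and \ref{P:mult}. In (a), the negative components have codimension $\le1$, so they lie in $\Icur$ by Lemma \ref{L:support}.
\end{proof}

\section{Derived equivalence and fibrations}\label{S:fib}

Let $Z\subseteq X\times Y$ be the support of $\cE$, with projections $p:Z\to X$ and $q:Z\to Y$. These are surjective with geometrically connected fibers, and $p^*K_X$ and $q^*K_Y$ have the same degree on every complete curve in $Z$ \cite[Lem.~6.4, 6.9 and 6.11]{huybrechtsFM}. Declare two points of $X(\cx)$ equivalent if they are joined by a chain of sets of the form $Z_y=p(q^{-1}(y))$. We call the equivalence classes \emph{leaves}.

\begin{pro}\label{P:leaves}
There exist a smooth variety $B$ over $K$, dense open subsets $X^\circ\subseteq X$ and $Y^\circ\subseteq Y$, and smooth proper morphisms $X^\circ\to B\leftarrow Y^\circ$ with geometrically connected fibers, such that\,:
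\begin{enumerate}
\item the fibers of $X^\circ_\cx\to B_\cx$ are leaves;
\item $Z$ is contained in the closed set $R_{XY}=(X^\circ\times_BY^\circ)\cup\big((X\smallsetminus X^\circ)\times(Y\smallsetminus Y^\circ)\big)$;
\item the fibers of both morphisms have numerically trivial canonical class.
\end{enumerate}
If $B$ is a curve, both morphisms extend to morphisms from $X$ and $Y$ to its smooth completion $\bar B$.
\end{pro}

\begin{proof}
We use the quotient theorem of Campana and Koll\'ar--Miyaoka--Mori \cite[IV.4.16]{kollar}. For a proper family of connected subsets of a normal proper variety, it gives a proper morphism, defined on a dense open subset, whose fibers are the classes of the equivalence relation generated by the family. We apply it to the $Z_y$ over $\cx$, and shrink the base so that it and the morphism are smooth.

The fibers have trivial normal bundle, so the base is an open subset of the Hilbert scheme of $X_\cx$. The union of its translates under $\Aut(\cx/K)$ descends to a smooth open subscheme $B$ of the Hilbert scheme of $X$. The universal family over $B$ maps to $X$ by a morphism that is \'etale, and is injective because distinct leaves are disjoint. Its image is $X^\circ$. This gives (a).

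Put $Y^\circ=Y\smallsetminus q(p^{-1}(X\smallsetminus X^\circ))$. Each $Z_y$ lies in a single leaf. Hence $Z^\circ:=p^{-1}(X^\circ)$ equals $q^{-1}(Y^\circ)$, and $Z^\circ\to B$ is constant on the fibers of $q$. The reduced image of $Z^\circ$ in $Y^\circ\times B$ is thus proper and bijective over the normal variety $Y^\circ$, so it is the graph of a morphism $Y^\circ\to B$. This morphism is proper with connected fibers, because $Z^\circ\to B$ is. It becomes smooth after shrinking $B$. This gives (b).

Suppose that $K_X$ has degree zero on all curves in a closed subset $S\subseteq X_\cx$. Lifting curves to $Z$, we see that the same holds for $K_Y$ on $q(p^{-1}S)$, and then for $K_X$ on $pq^{-1}qp^{-1}(S)$. Starting with a point and iterating, we exhaust a leaf by countably many closed sets with this property. Every irreducible curve in the leaf lies in one of them. This gives (c).

Finally, let $B$ be a curve. If $X\dashrightarrow\bar B$ were undefined at $x$, the closure of its graph would contain $\{x\}\times\bar B$. Then $x$ would lie in the closure of a general fiber of $X^\circ\to B$, which is impossible since that fiber is complete. The same applies to $Y$.
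\end{proof}

Let $\eta$ be the generic point of $B$, and let $d=\dim X_\eta=\dim Y_\eta$. Define $R_{XX}$, $R_{YX}$ and $R_{YY}$ in the same way as $R_{XY}$. These closed sets contain the diagonals and are stable under composition of relations. The refined intersection product \cite[Ch.~8]{fulton} therefore defines an associative composition on the groups $\CH_*(R_{\bullet\bullet})$. It is compatible with push-forward to the products of $X$ and $Y$. It is also compatible with the restriction maps, such as
\[\CH_{n-i}(R_{XY})\longrightarrow\CH_{d-i}(X_\eta\times_\eta Y_\eta),\]
because $(X^\circ\times_BY^\circ)\times X^\circ$ and $X^\circ\times(Y^\circ\times_BX^\circ)$ meet transversally, and similarly for the other triples. These restriction maps are surjective.

The localized Chern character \cite[Ch.~18]{fulton} lifts $f$ and $f^{-1}$ to $\CH_*(R_{XY})$ and $\CH_*(R_{YX})$. By Riemann--Roch with supports, the lifts are still inverse to each other. They restrict to an ungraded isomorphism $f_\eta:\h(X_\eta)\to\h(Y_\eta)$ over $K(B)$ and its inverse.

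\begin{pro}\label{P:spread}
Suppose $n\le4$. If $f_\eta$ is elementary, then so is $f$. In particular, $f$ is elementary if $d\le2$.
\end{pro}

\begin{proof}
Choose $u=\prod(1+x_j)^{\pm1}\in U(\h(Y_\eta))$ such that $uf_\eta$ has degree $0$. Lift each $x_j$ to a homogeneous element $\tilde x_j\in\CH_*(R_{YY})$ of the same nonzero degree. It is nilpotent for dimension reasons. Hence $\tilde u=\prod(1+\tilde x_j)^{\pm1}$ is defined, lifts $u$, and pushes forward to an element of $U(\h(Y))$.

The negative components of $\tilde uf$ and of $f^{-1}\tilde u^{-1}$ vanish on the generic fiber, and so over a dense open subset of $B$. By the localization sequence, they are represented by cycles supported on products of proper closed subsets of $X$ and $Y$. These cycles have dimension $\ge n+1$, and $2(n-1)\le n+2$. So they lie in $\Icur$ by Lemma \ref{L:support}. By Corollary \ref{C:criterion}(b), $\tilde uf$ is elementary, and hence so is $f$. The last assertion follows from Corollary \ref{C:criterion}(a).
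\end{proof}

When the leaves are divisors, we need to know that $f_\eta$ itself comes from an equivalence.

\begin{lem}\label{L:kernel}
If $B$ is a curve, then $f_\eta$ is the Mukai vector of a $K(B)$-linear equivalence $D^b(X_\eta)\simeq D^b(Y_\eta)$.
\end{lem}

\begin{proof}
Shrink $B$ so that it is affine and has an \'etale coordinate $t$. By Proposition \ref{P:leaves}(b), the restriction $\cE^\circ$ of $\cE$ to $X^\circ\times Y^\circ$ is still an invertible kernel. Hence
\[\Ext^i(\cE^\circ,\cE^\circ)\simeq\Ext^i_{X^\circ\times X^\circ}(\cO_\Delta,\cO_\Delta).\]
This group is zero for $i<0$. For $i=0$ it is $\cO(B)$, acting through $X^\circ$. So $t$, acting through $Y^\circ$, agrees with some $t'\in\cO(B)$ acting through $X^\circ$. Since $Z^\circ$ maps onto the diagonal of $B\times B$, we have $t'=t$. Thus the function $s=t\otimes1-1\otimes t$ acts by zero on $\cE^\circ$.

In an open neighborhood of the support of $\cE^\circ$, the equation $s=0$ defines $\iota:X^\circ\times_BY^\circ\hookrightarrow X^\circ\times Y^\circ$. To write $\cE^\circ=\iota_*\cE'$ is to give a morphism of derived $K[s]$-algebras $K[s]/(s)\to\operatorname{REnd}(\cE^\circ)$. Such a morphism exists, because $\tau_{\le0}\operatorname{REnd}(\cE^\circ)$ is the ordinary ring $\End(\cE^\circ)$, in which $s=0$.

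The relative kernel $\cE'$ defines the same equivalence $D_{\rm qc}(X^\circ)\simeq D_{\rm qc}(Y^\circ)$ as $\cE^\circ$. This equivalence is $\cO(B)$-linear, so it localizes to an equivalence of the generic fibers, with kernel $\cE'_\eta$. The tangent bundle of $B$ is trivial at $\eta$, so Riemann--Roch for $\iota$ gives $f_\eta=v(\cE'_\eta)$.
\end{proof}

\section{Derived equivalence and irregular threefolds}\label{S:threefolds}

The aim of this section is to prove Theorem \ref{T:B}. We first treat the threefolds that will occur as generic fibers.

\begin{pro}\label{P:irregular}
Suppose that $n=3$, that $K_X$ and $K_Y$ are numerically trivial, and that $H^1(X,\cO_X)\neq0$. Then $f$ is elementary.
\end{pro}

\begin{proof}
Let $a:X\to T$ be the morphism to the Albanese torsor. Since $K_X$ is numerically trivial, $A=\Aut^0(X)$ is an abelian variety, and it acts on $T$ through an isogeny onto the Albanese variety (see \cite{beauville}). Let $\Gamma$ be the kernel of this isogeny, and let $S$ be a fiber of $a$ over $\bar K$. Then
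\[X_{\bar K}=(A\times S)/\Gamma.\]
Define $T'$, $A'$, $\Gamma'$ and $S'$ likewise for $Y$. By Popa--Schnell, $\dim A=\dim A'$. If $\dim A\ge2$, then $\dim S\le1$. In this case the identity of $\h(X)$ lies in $\Iab$, and Corollary \ref{C:criterion}(b) applies. So assume that $A$ and $A'$ are elliptic curves.

By Rouquier's theorem (\cite[Thm.~4.18]{rouquier}, \cite[Lem.~3.1]{popaschnell}), there is an isomorphism of algebraic groups over $\bar K$
\[G:=A\times\pic^0(X)\simeq A'\times\pic^0(Y)\]
such that, whenever $(\alpha,L)$ corresponds to $(\alpha',L')$,
\begin{equation}\label{E:rouquier}
(\alpha\times\alpha')^*\cE\simeq\cE\otimes(L^{-1}\boxtimes L').
\end{equation}

Suppose first that this isomorphism identifies $\pic^0(X)$ with $\pic^0(Y)$. Then the cohomology sheaves of $\cE|_{X\times\{y\}}$ are invariant under tensoring by $\pic^0(X)$. Given a curve in $Z_y$, pull back to its normalization $C$ one of these sheaves whose support contains the curve. Taking the determinant of the torsion-free quotient shows that $\pic^0(X)\to\pic^0(C)$ is zero. So $a$ contracts every $Z_y$, and hence every leaf. Thus $d\le2$, and Proposition \ref{P:spread} applies.

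We may therefore assume that $G\to A\times A'$ is an isogeny. The two sides of \eqref{E:rouquier} form families over $G$. Their members have only scalar endomorphisms and no negative self-extensions. By cohomology and base change, the two families are isomorphic up to a line bundle on $G$. Now restrict to $G\times S\times S'$, where the Poincar\'e bundles come from $G$. For the finite \'etale map $\nu:G\times S\times S'\to X\times Y$, we obtain
\[\nu^*\cE\simeq\mathcal L\boxtimes\cE|_{S\times S'}\]
with $\mathcal L$ a line bundle on $G$. An isogeny induces an isomorphism of motives. So the pull-back of $f$ to $(A\times A')\times(S\times S')$ is an external product
\begin{equation}\label{E:product}
e^\ell\times\tilde\psi,\qquad\ell\in\CH^1(A\times A').
\end{equation}

We next decompose $\h(X)$ over $K$. Translations by torsion points act trivially on $\h(A)$. Hence $\h(X_{\bar K})=\h(A)\otimes\h(S)^\Gamma$, and $a^*$ identifies $\h(T_{\bar K})$ with $\h(A)$. Let $o$ be a zero-cycle of degree $1$ on $T$, with rational coefficients. Let $\mu,\operatorname{pr}:A\times X\to X$ be the action and the projection. The correspondence $|\Gamma|^{-1}\operatorname{pr}_*\mu^*\circ(a^*o)$ is defined over $K$, and over $\bar K$ it is a projector onto $\one\otimes\h(S)^\Gamma$. Let $M$ be its image. The multiplication map $\h(T)\otimes M\to\h(X)$ is an isomorphism over $\bar K$, hence over $K$. Likewise $\h(Y)=\h(T')\otimes M'$.

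By \eqref{E:product}, over $\bar K$ we have
\[f=\varphi\otimes\psi,\qquad\varphi\in\Hom^*(\h(T),\h(T')),\quad\psi\in\Hom^*(M,M').\]
We may scale $\varphi$ so that its component of codimension $0$ is $[T\times T']$. The unit motive is a summand of each of the four factors, so the invertibility of $f$ implies that of $\varphi$ and $\psi$. For instance, if $\one\xrightarrow{i}M\xrightarrow{r}\one$ is the identity, then $(1\otimes r)f^{-1}(1\otimes\psi i)$ is a left inverse of $\varphi$.

For $\sigma\in\gal(\bar K/K)$ we have $\varphi^{-1}\sigma(\varphi)\otimes\psi^{-1}\sigma(\psi)=1$. Composing with $1\otimes i$ and $1\otimes r$ shows that $\sigma(\varphi)$ is a scalar multiple of $\varphi$. By our normalization the scalar is $1$, so $\varphi$ is defined over $K$.

By Corollary \ref{C:criterion}(a), there is $u\in U(\h(T'))$ such that $b=u\varphi$ has degree $0$. Then $u\otimes1\in U(\h(Y))$, and over $\bar K$ we have $(u\otimes1)f=b\otimes\psi$. The negative components of $\psi$ and $\psi^{-1}$ are cycles of codimension $\le1$ on a product of two surfaces, so they lie in $\Icur$. Hence those of $(u\otimes1)f$ and its inverse lie in $\Iab$. We conclude by Corollary \ref{C:criterion}(b).
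\end{proof}

\begin{proof}[Proof of Theorem \ref{T:B}]
Since $K_X$ is not numerically trivial, Proposition \ref{P:leaves}(c) gives $d\le3$. If $d\le2$, then $f$ is elementary by Proposition \ref{P:spread}.

Suppose $d=3$, and let $F$ be a general fiber of $X_\cx\to\bar B_\cx$. As $K_F$ is numerically trivial, Riemann--Roch gives $\chi(\cO_F)=0$. If $H^1(F,\cO_F)$ were zero, then $K_F$ would have a nonzero section and $F$ would be a Calabi--Yau threefold, contrary to our assumption. So Lemma \ref{L:kernel} and Proposition \ref{P:irregular}, applied over $K(B)$, show that $f_\eta$ is elementary. By Proposition \ref{P:spread}, so is $f$.
\end{proof}

\section{Derived equivalent uniruled fourfolds and zero-cycles}\label{S:uniruled}

A rationally connected fourfold can be fibered in Calabi--Yau threefolds, as a pencil of quintics in $\mathbb P^4$ shows. In that case we cannot control $f_\eta$, and we work on the total space instead.

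\begin{lem}\label{L:diagonal}
Let $V$ and $W$ be smooth projective complex fourfolds, with $\CH_0(V)$ supported on a curve.
\begin{enumerate}
\item Multiplication by any divisor class, viewed as a morphism $\h(V)\to\h(V)(1)$, lies in $\Icur$.
\item If $\CH_0(W)$ is also supported on a curve, then every element of $\Hom^*(\h(V),\h(W))$ of negative degree lies in $\Icur$.
\end{enumerate}
\end{lem}

\begin{proof}
By Bloch--Srinivas \cite{blochsrinivas}, $\Delta_V$ is the sum of a cycle supported on $V\times C$ and a cycle supported on $D\times V$, where $C$ is a curve and $D$ is a divisor. The first cycle lies in $\Icur$ by Lemma \ref{L:support}(b). Let $j:\tilde D\to V$ be a resolution of $D$. For some correspondence $\gamma$ from $\tilde D$ to $V$, we then have
\[\Delta_V\equiv\gamma\circ j^*\quad\text{and, by transposing,}\quad\Delta_V\equiv j_*\circ{}^t\gamma\pmod{\Icur}.\]

For a divisor class $H$, it follows that $H\equiv\gamma\circ(j^*\circ H\circ j_*)\circ{}^t\gamma$. The middle term is the pull-back of a $3$-cycle on $V\times V$ to $\tilde D\times\tilde D$. It is a $1$-cycle, so (a) follows from Lemma \ref{L:support}(a).

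For (b), let $j':\tilde D'\to W$ and $\gamma'$ be the corresponding data for $W$. Any correspondence $z$ is congruent to $j'_*\circ{}^t\gamma'\circ z\circ\gamma\circ j^*$, which is supported on $D\times D'$. If $z$ has negative degree, then it has dimension $\ge5$, and Lemma \ref{L:support}(b) applies.
\end{proof}

\begin{pro}\label{P:zero}
Suppose that $n=4$, that $\CH_0(X_\cx)$ is supported on a curve, and that $Y$ is uniruled. Then $\CH_0(Y_\cx)$ is supported on a curve, and $f$ is elementary.
\end{pro}

\begin{proof}
We first work over $\cx$. By Lemma \ref{L:diagonal}(a), multiplication by $K_X$ lies in the ideal $\Icur$. By \eqref{E:K}, so does
\[K_Y=f\circ K_X\circ f^{-1}.\]
Hence $K_Y\cdot\CH_1(Y)$ lies in the image of $\CH_*(C)$ under a correspondence, for some possibly disconnected curve $C$. Only the components of dimension $\le1$ of this correspondence produce zero-cycles. So $K_Y\cdot\CH_1(Y)$ is supported on a curve in $Y$.

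A general point $y\in Y$ lies on a rational curve $R$ with $\deg(K_Y\cdot R)<0$, and $K_Y\cdot R$ is then a nonzero multiple of $y$ in $\CH_0(Y)$. Since general points generate $\CH_0(Y)$, we have $\CH_0(Y)=K_Y\cdot\CH_1(Y)$. This proves the first assertion.

By Lemma \ref{L:diagonal}(b), the negative components of $f$ and $f^{-1}$ lie in $\Icur$ over $\cx$, and hence over $K$. Now apply Corollary \ref{C:criterion}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:A}]
As $X$ is uniruled, $K_X$ is not numerically trivial, so $d\le3$. By Proposition \ref{P:spread} we may assume $d=3$. By Proposition \ref{P:zero} it then suffices to show that $Y$ is uniruled, and we may work over $\cx$.

The general fiber of $X\to\bar B$ is not uniruled. So some rational curve dominates $\bar B$, and $\bar B=\mathbb P^1$. The canonical bundle of the generic fiber of $Y\to\mathbb P^1$ is numerically trivial, hence torsion \cite{beauville}. We can therefore write
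\[K_Y\sim_\rat cF+N,\]
where $F$ is a fiber, $c\in\rat$, and $N$ is an effective vertical $\rat$-divisor whose support contains no whole fiber. Since $\kappa(Y)=\kappa(X)=-\infty$, we have $c<0$.

Let $\Sigma\subset Y$ be a very general complete intersection surface, with an ample class $H$. The support of $N|_\Sigma$ contains no whole fiber of $\Sigma\to\mathbb P^1$. By Zariski's lemma, its components have negative definite intersection matrix. So there is an effective $\rat$-combination $N'$ of these components such that $H+N'$ is orthogonal to all of them. The class $H+N'$ is nef, and
\[K_Y|_\Sigma\cdot(H+N')=c\,(F|_\Sigma\cdot H)<0.\]
Thus $K_Y|_\Sigma$ is not pseudo-effective, and since $\Sigma$ is very general, neither is $K_Y$. By \cite{BDPP}, $Y$ is uniruled.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:C}]
By Theorem \ref{T:B}, we may assume that $X_\cx$ maps to a curve with general fiber a Calabi--Yau threefold $F$. Let $X_\cx\dashrightarrow W$ be the maximal rationally connected fibration, with $W$ smooth and projective. Its general fiber has positive dimension, and it dominates the curve because $F$ is not uniruled. Hence $F$ dominates $W$, and we may assume $\dim W\le2$.

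The variety $W$ has no nonzero holomorphic $1$-forms or $2$-forms, because $F$ has none. Pluricanonical forms on $W$ pull back to holomorphic tensors on $F$. By Bochner's principle these are parallel for a Ricci-flat metric, so a nonzero one vanishes nowhere. It follows that all plurigenera of $W$ are at most $1$. Bloch's conjecture holds for surfaces not of general type \cite{BKL}, so $\CH_0(X_\cx)=\CH_0(W)=\rat$. Theorem \ref{T:A} now applies.
\end{proof}

\begin{rem}\label{R:open}
Two kinds of fourfolds are not covered by our theorems. The first are those with numerically trivial canonical class. The second are those fibered in Calabi--Yau threefolds that do not satisfy the hypothesis of Theorem \ref{T:A}, such as the product of a Calabi--Yau threefold and a curve. In the second case, the component of degree $-1$ of $f_\eta$ may be a cycle of codimension $2$ on a product of two Calabi--Yau threefolds, and we do not know how to control it. Proposition \ref{P:spread} and Lemma \ref{L:kernel} show that this case would follow if the Mukai vector of every equivalence between Calabi--Yau threefolds were elementary.
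\end{rem}

\end{document}
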